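\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\inte}{\operatorname{int}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{Shapes of Siegel Disks of Entire Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
There are transcendental entire functions with a bounded Siegel disk whose boundary is a pseudo-circle, and such boundaries approximate every Jordan curve. There is also a transcendental entire function with a Cremer point that has no small cycles.
\end{abstract}

\maketitle

Let $f$ be an entire function with $f(0)=0$ and $f'(0)=e^{2\pi i\theta}$, where $\theta$ is irrational. When $f$ is conformally conjugate to a rotation near $0$, we write
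$$\begin{array}{lcl}
\Delta(f) &=& \textrm{the largest domain about $0$ on which $f$ is conjugate to a rotation,}\\
H_f &=& \textrm{the conformal map from a round disk (or $\C$) onto $\Delta(f)$ with}\\
&& H_f(0)=0,\quad H_f'(0)=1,\quad f(H_f(w))=H_f(e^{2\pi i\theta}w).
\end{array}$$
The domain $\Delta(f)$ is the \emph{Siegel disk} of $f$, and the images under $H_f$ of circles centered at $0$ are its \emph{invariant curves}. When there is no such conjugacy, $0$ is a \emph{Cremer point}. It has \emph{small cycles} if each of its neighborhoods contains a whole periodic cycle other than $\{0\}$.

Douady and Sullivan conjectured that Siegel disks of rational maps are Jordan domains. Siegel disks of entire functions can be unbounded, so for entire functions the problem is whether every \emph{bounded} Siegel disk is a Jordan domain. As far as we know this has remained open, the counterexample of Ch\'eritat \cite{Cheritat} being defined only on part of the plane. Theorem \ref{t:Siegel} gives a negative answer: the boundary of a bounded Siegel disk of an entire function can be a pseudo-circle, and so contain no arc at all. Corollary \ref{c:Hausdorff} shows that these boundaries approximate any Jordan curve in the Hausdorff metric. Theorem \ref{t:Cremer} shows that a Cremer point of an entire function need not have small cycles. Neither problem is settled here for rational maps.

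\subsection*{Acknowledgments}
Section 1 uses Lindsey's idea \cite{Lindsey} of prescribing the shape of a dynamically defined set by means of a fundamental polynomial of Lagrange interpolation. Such a polynomial has its roots along a given curve, is almost constant inside the curve, and is very large outside. Theorem \ref{t:fields} carries this idea from maps to vector fields.

Perturbing a periodic map by a flow that commutes with it is the method of Anosov and Katok \cite{AK}. It was used to produce pseudo-circles by Handel \cite{Handel}, Herman \cite{Herman} and Ch\'eritat \cite{Cheritat}, who uses Runge's theorem where we use Theorem \ref{t:fields}. Siegel disks are confined by nearby cycles in \cite{ABC}. Lemma \ref{l:glue} is a form of Shishikura's surgery principle \cite{Shishikura}, and the crooked paths of Lemma \ref{l:crooked} go back to Bing \cite{Bing}. What is new is the passage to entire functions in Section 2.

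\section{Lagrange interpolation and vector fields}

Write $\D_r=\{|w|<r\}$ and $\D=\D_1$. Rotations are centered at $0$, and the identity is the rotation of order $1$. A real number $\theta$ is \emph{Diophantine} if there are $c,\tau>0$ with $|\theta-p/q|\ge cq^{-\tau}$ for all rationals $p/q$. Such numbers are dense. Let $\E$ be the set of entire functions $f$ without critical points such that $f(0)=0$ and $f'(0)=e^{2\pi i\theta}$ with $\theta$ Diophantine. By Siegel's theorem, $\Delta(f)$ is defined for every $f\in\E$.

Let $C$ be an analytic Jordan curve, and let $\varphi(w)=cw+c_0+c_1/w+\cdots$ map $\{|w|>1\}$ conformally onto the outside of $C$. The \emph{$n$th nodes} of $C$ are the points $\varphi(e^{2\pi ik/n})$, $1\le k\le n$. The polynomial used in \cite{Lindsey} is
$$\omega_n(z)=c^{-n}\prod_{k=1}^n\bigl(z-\varphi(e^{2\pi ik/n})\bigr).$$

\begin{theorem}\cite{Curtiss}\label{t:Curtiss}
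As $n\to\infty$, $\omega_n\to-1$ uniformly on compact sets inside $C$, and $\omega_n(\varphi(w))/(w^n-1)\to1$ uniformly on compact subsets of $\{|w|>1\}$.
\end{theorem}

The following consequence is classical.

\begin{corollary}\label{c:interp}
Let $v$ be holomorphic near the closed region bounded by $C$, and let $v_n$ be the polynomial of degree less than $n$ that agrees with $v$ at the $n$th nodes. Then $v_n\to v$ locally uniformly inside $C$. If $C$ and $v$ are invariant under a rotation $R$ of order $q$, and $q$ divides $n$, then $\omega_n\circ R=\omega_n$ and $v_n\circ R=v_n$.
\end{corollary}

\begin{proof}
For a contour $\Gamma$ slightly outside $C$, Hermite's formula reads
$$v(z)-v_n(z)=\frac1{2\pi i}\int_\Gamma\frac{\omega_n(z)}{\omega_n(\zeta)}\,\frac{v(\zeta)}{\zeta-z}\,d\zeta .$$
This tends to $0$ by Theorem \ref{t:Curtiss}. In the symmetric case $\varphi$ commutes with $R$, by uniqueness of the conformal map. So $R$ permutes the nodes. The two identities follow from $R^n=\id$ and from uniqueness of the interpolating polynomial.
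\end{proof}

We regard an entire function $X$ as a vector field. Its \emph{flow} consists of the real-time solutions of $\dot z=X(z)$.

\begin{theorem}\label{t:fields}
Let $R$ be a rotation of order $q$. Let $h$ map $\D$ conformally onto an $R$-invariant domain $\Omega$, with $h(0)=0$. Fix $0<s<r<1$ and put $C=h(\partial\D_r)$. For large multiples $n$ of $q$ there are entire vector fields $X_n$ and $X_n^*$, commuting with $R$, such that
\begin{enumerate}
\item $X_n$ vanishes only at $0$,
\item $X_n^*$ vanishes exactly at $0$ and at the $n$th nodes of $C$, and
\item for either field there is a conformal map $h_n$ on $\D_s$ that fixes $0$, commutes with $R$, and conjugates $w\mapsto e^{2\pi it}w$ to the flow. Moreover $h_n\to h$ uniformly on $\D_s$.
\end{enumerate}
\end{theorem}

\begin{proof}
The map $k=h^{-1}$ commutes with $R$. Write $k(z)/(zk'(z))=e^{v(z)}$, with $v$ holomorphic on $\Omega$ and $v(0)=0$. Then $v\circ R=v$. Take $v_n$ as in Corollary \ref{c:interp} and set
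$$X_n(z)=2\pi i\,z\,e^{v_n(z)-v_n(0)},\qquad X_n^*(z)=X_n(z)\,\frac{\omega_n(z)}{\omega_n(0)}.$$
These fields commute with $R$ and satisfy (i) and (ii).

Write either one as $2\pi i\,z\,u_n(z)$. Inside $C$ the function $u_n$ has no zeros, $u_n(0)=1$, and $u_n\to e^v$ locally uniformly by Theorem \ref{t:Curtiss} and Corollary \ref{c:interp}. Hence the functions
$$k_n(z)=k'(0)\,z\,\exp\int_0^z\Bigl(\frac1{u_n(\zeta)}-1\Bigr)\frac{d\zeta}{\zeta}$$
converge to $k$ locally uniformly inside $C$. They commute with $R$ and satisfy $zu_nk_n'=k_n$. For large $n$, $k_n$ has an inverse branch $h_n$ on $\D_s$, and $h_n\to h$. The identity $zu_nk_n'=k_n$ says that $t\mapsto h_n(e^{2\pi it}w)$ is a trajectory of the field.
\end{proof}

We also need the stability of Diophantine rotations. This is what the Newton-iteration proof of Siegel's theorem establishes; see \cite[\S II.6]{CG} for that proof and \cite{Risler} for the extension to all Brjuno numbers.

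\begin{theorem}\label{t:KAM}
Let $\lambda=e^{2\pi i\theta}$ with $\theta$ Diophantine, and let $0<r<r'$. Suppose the holomorphic maps $g_n:\D_{r'}\to\C$ satisfy $g_n(0)=0$ and $g_n'(0)=\lambda$, and converge uniformly to $w\mapsto\lambda w$. Then for large $n$ there are conformal maps $\Phi_n:\D_r\to\D_{r'}$ fixing $0$ such that $g_n(\Phi_n(w))=\Phi_n(\lambda w)$, and $\Phi_n\to\id$ uniformly.
\end{theorem}

\begin{corollary}\label{c:entire}
Let $G$ be holomorphic and without critical points on a Jordan domain $U$. Suppose a conformal map $\Phi:\D\to U$ with $\Phi(0)=0$ conjugates a Diophantine rotation to $G$. Then there are $g_n\in\E$ such that
\begin{enumerate}
\item $g_n\to G$ locally uniformly on $U$,
\item each compact subset of $\Phi(\D)$ lies in $\Delta(g_n)$ for large $n$, and
\item each curve $\Phi(\partial\D_r)$, $r<1$, is a uniform limit of invariant curves of the $g_n$.
\end{enumerate}
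\end{corollary}

\begin{proof}
Write $G'=G'(0)e^v$ with $v(0)=0$. Corollary \ref{c:interp}, applied to curves exhausting $U$, gives polynomials $v_n\to v$ locally uniformly on $U$. Put
$$g_n(z)=G'(0)\int_0^ze^{v_n(\zeta)-v_n(0)}\,d\zeta .$$
Then $g_n\in\E$ and (i) holds. Theorem \ref{t:KAM}, applied to $\Phi^{-1}\circ g_n\circ\Phi$, gives (ii) and (iii).
\end{proof}

\section{Periodic models and quasiconformal surgery}

The method of Anosov and Katok needs maps of finite order, and no nonlinear entire function has finite order near a fixed point. In this section we replace an entire function by a map that is close to it on a large disk and has finite order near a continuum protruding from that disk. We then lengthen the continuum, perturb the map by a flow, and return to an entire function.

A compact set is \emph{full} if its complement is connected. A full continuum has arbitrarily small neighborhoods that are Jordan domains. A \emph{periodic model} is a triple $(F,L,T)$ such that
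\begin{itemize}
\item $L$ is compact, $T$ and $L\cup T$ are full continua, and $0\in\inte T$;
\item $F$ is holomorphic and has no critical points near $L\cup T$;
\item $F(0)=0$, $F(T)=T$, and $F^q=\id$ near $T$ for some $q\ge1$;
\item every point of $\partial T$ has an iterate outside $L$.
\end{itemize}
The least such $q$ is the \emph{order} of the model.

If $O$ is a small Jordan neighborhood of $T$, then the component of $\bigcap_{j<q}F^j(O)$ containing $T$ is simply connected and invariant. Thus $T$ has arbitrarily small invariant simply connected neighborhoods. On each of them a Riemann map conjugates $F$ to a rotation of order $q$.

We use the following standard facts \cite{AB}. A Beltrami coefficient $\mu$ on $\C$ with $\|\mu\|_\infty<1$ belongs to a unique quasiconformal homeomorphism $\psi^\mu$ of $\C$ fixing $0$ and $1$. If an orientation-preserving local diffeomorphism $G$ on an open set $M$ satisfies $G^*\mu=\mu$ there, then $\psi^\mu\circ G\circ(\psi^\mu)^{-1}$ is holomorphic and has no critical points on $\psi^\mu(M)$. If $\sup_k\|\mu_k\|_\infty<1$ and $\mu_k\to0$ almost everywhere, then $\psi^{\mu_k}$ and its inverse tend to the identity locally uniformly. We abbreviate this conclusion as $\psi^{\mu_k}\to\id$.

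\begin{lemma}\label{l:glue}
Let $M\subset\C$ be open, let $S\subset\C$ be closed, and fix $m\in\mathbb N$. Let $F_k:M\to\C$ be orientation-preserving local diffeomorphisms, holomorphic off $S$, whose maximal dilatations tend to $1$. Suppose that every $F_k$-orbit starting in $S\cap M$ leaves $M$ within $m$ steps. Then there are quasiconformal maps $\psi_k\to\id$ fixing $0$ such that
\begin{enumerate}
\item $\psi_k\circ F_k\circ\psi_k^{-1}$ is holomorphic and has no critical points on $\psi_k(M)$, and
\item $\psi_k$ is conformal on every open set $V\subset M$ with $F_k(V)\subset V$.
\end{enumerate}
\end{lemma}

\begin{proof}
If the orbit of $z\in M$ first leaves $M$ at time $n$, let $\mu_k(z)$ be the Beltrami coefficient of $F_k^n$ at $z$. At all other points of $\C$ put $\mu_k=0$. Orbits that never leave $M$ never meet $S$, so $F_k^*\mu_k=\mu_k$ on all of $M$. An orbit visits $S$ at most $m$ times before it leaves $M$, so $\|\mu_k\|_\infty\to0$. Take $\psi_k=\psi^{\mu_k}$.
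\end{proof}

From now on $D$, $D'$ and $D_n$ denote closed round disks centered at $0$.

\begin{lemma}\label{l:rational}
Let $f\in\E$. Suppose that $H_f$ is defined near $\overline{\D}_r$ and that $H_f(\D_r)\not\subset D$. Then there are a closed round disk $L$ with $D\subset\inte L$, periodic models $(G_k,L,T_k)$ of orders $q_k\to\infty$, and conformal maps $H_k$ near $\overline{\D}_r$ fixing $0$, such that
\begin{enumerate}
\item $G_k\to f$ uniformly on $L$, and $H_k\to H_f$ uniformly on $\overline{\D}_r$,
\item $T_k=H_k(\overline{\D}_r)$, and $H_k$ conjugates a rotation of order $q_k$ to $G_k$, and
\item $L\cup T_k$ is a closed Jordan domain.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $H=H_f$ and $T=H(\overline{\D}_r)$, and let $e$ be a point of $T$ of largest modulus. Then $e\notin D$. The function $|z+e|$ attains its maximum on $T$ only at $e$. Since $T\subset\{|z|\le|e|\}$, this maximum is nondegenerate along the analytic curve $\partial T$. So for small $\delta>0$ the disk
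$$L=\{z:|z+e|\le2|e|-\delta\}$$
contains $D$ in its interior, and $\partial L$ meets $\partial T$ in exactly two points, transversally. Choose $\eta>0$ and a closed arc $I\subset\partial\D$ so that $H$ is defined near $\overline{\D}_{r+2\eta}$ and the set
$$E=H(\{\rho\zeta: r\le\rho\le r+2\eta,\ \zeta\in I\})$$
is disjoint from $L$.

Let $f'(0)=e^{2\pi i\theta}$, and take reduced fractions $\theta_k=p_k/q_k\to\theta$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,r+\eta]$ and to $0$ on $[r+2\eta,\infty)$. Define
$$F_k(H(w))=f\bigl(H(we^{2\pi i(\theta_k-\theta)\chi(|w|)})\bigr)\qquad(|w|\le r+2\eta),$$
and put $F_k=f$ elsewhere. This is $f$ composed with a diffeomorphism that tends to the identity in $C^1$. It is holomorphic off $S=H(\{r+\eta\le|w|\le r+2\eta\})$.

In the coordinate $w$, the map $F_k$ turns each circle through an angle between $\theta$ and $\theta_k$. As $\theta$ is irrational, there is an $m$ such that, for all large $k$, each such rotation brings every point of $\partial\D$ into $I$ within $m$ steps. So every orbit in $S$ reaches $S\cap E$ within $m$ steps.

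Apply Lemma \ref{l:glue} with $M=\C\setminus(S\cap E)$, which contains $L$ and the invariant set $H(\D_{r+\eta})$. Put $G_k=\psi_k\circ F_k\circ\psi_k^{-1}$ and $H_k=\psi_k\circ H$. The maps $H_k$ are conformal on $\D_{r+\eta}$ and converge to $H$, so their derivatives converge on $\overline{\D}_r$ as well. This gives (i) and (ii). For large $k$ the curve $\partial T_k$ still crosses $\partial L$ at exactly two points, which gives (iii). Finally, every $G_k$-orbit in $\partial T_k$ meets $H_k(I)$, and this arc is disjoint from $L$ for large $k$.
\end{proof}

The next lemma is what lets the domains of our maps exhaust the plane.

\begin{lemma}\label{l:hair}
Let $(F,L,T)$ be a periodic model of order $q$ in which $L$ is a closed round disk and both $T$ and $L\cup T$ are closed Jordan domains. For any $D'$ there are homeomorphisms $\psi_k\to\id$ fixing $0$, and periodic models $(G_k,\psi_k(L),T_k)$ of order $q$, such that
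\begin{enumerate}
\item $\psi_k(T)\subset T_k\not\subset D'$, and
\item $G_k=\psi_k\circ F\circ\psi_k^{-1}$ on $\psi_k(L\cup T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first attach a cycle of arcs to $T$. Let $e_0$ be a point of $T$ farthest from the center of $L$, so that $e_0\notin L$. Let $\gamma_0:[0,\tau_0]\to\C$ be an affine parametrization of a segment that starts at $e_0$, points directly away from that center, and ends outside $D'$. Its image $\Gamma_0$ meets $L\cup T$ only at $e_0$. For $1\le j<q$ let $e_j$ be the point of $\partial T$ with $F(e_j)=e_{j-1}$. These $q$ points are distinct.

Suppose $\gamma_{j-1}:[0,\tau_{j-1}]\to\C$ has been defined, where $1\le j<q$. Let $\gamma_j$ be its lift under $F$ starting at $e_j$. The lift is real analytic, and it can be continued as long as it remains in $L\cup T$. There are two cases.
\begin{itemize}
\item If the lift exists on $[0,\tau_{j-1}]$ and stays in $L$, put $\sigma_j=\tau_j=\tau_{j-1}$.
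\item Otherwise let $\sigma_j=\inf\{t:\gamma_j(t)\notin L\}$, which is less than $\tau_{j-1}$. By analyticity, $\gamma_j((\sigma_j,\tau_j])$ is disjoint from $L$ if $\tau_j\in(\sigma_j,\tau_{j-1})$ is close enough to $\sigma_j$. Fix such a $\tau_j$.
\end{itemize}
Let $\Gamma_j=\gamma_j([0,\tau_j])$. Since $\gamma_j([0,\sigma_j])\subset L\cup\{e_j\}$, we may take $\tau_j$ so close to $\sigma_j$ that $\Gamma_j\cap\Gamma_0=\emptyset$.

We have $F^j\circ\gamma_j=\gamma_0$ on $[0,\tau_j]$. Hence $\gamma_j$ extends to a conformal map near $[0,\tau_j]$, and $\Gamma_j\cap T=\{e_j\}$. If $\Gamma_i$ met $\Gamma_j$ for some $i<j$, then applying $F^i$ would show that $\Gamma_0$ meets $\Gamma_{j-i}$. So the arcs are pairwise disjoint. Put
$$T^+=T\cup\Gamma_0\cup\dots\cup\Gamma_{q-1}.$$
Each of $T^+$ and $L\cup T^+$ is a closed Jordan domain with finitely many disjoint arcs attached at one endpoint, and is therefore a full continuum.

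Next we extend $F$ as a smooth periodic map. For $1\le j<q$ choose an increasing diffeomorphism $s_j$ of $\R$ that is the identity near $(-\infty,\sigma_j]$ and satisfies $s_j(\tau_j)=\tau_{j-1}$. Put $s_0=(s_1\circ\dots\circ s_{q-1})^{-1}$. Define $G=F$ near $L\cup T$, and define $G$ near $\Gamma_j$ by
$$G(\gamma_j(x+iy))=\gamma_{j-1}(s_j(x)+iy),$$
with indices taken modulo $q$. For $j\ge1$ the two definitions agree near $\Gamma_j\cap(L\cup T)=\gamma_j([0,\sigma_j])$. For $j=0$ they agree near $e_0$, because $F^q=\id$ there. So $G$ is an orientation-preserving local diffeomorphism near $L\cup T^+$, with $G(T^+)=T^+$ and $G^q=\id$ near $T^+$. Every point of $\partial T^+$ has an iterate outside $L$, since every point of $\Gamma_j$ has an iterate in $\Gamma_0$.

It remains to make $G$ holomorphic. Let $\nu$ be $0$ near $T$, and let it be the Beltrami coefficient of $G^j$ near $\Gamma_j$. Then $G^*\nu=\nu$ near $T^+$. Choose small $G$-invariant open sets $N_1\supset N_2\supset\cdots$ with intersection $T^+$ and with $\sup_{N_1}|\nu|<1$. Let $L^+$ be an open neighborhood of $L$ on which $G=F$. Define $\mu_k=\nu$ on $N_k$. At a point of $L^+\setminus N_k$ whose orbit stays in $L^+$ until it enters $N_k$, define $\mu_k$ by pulling back $\nu$ from the point of first entry. Put $\mu_k=0$ elsewhere. Then $G^*\mu_k=\mu_k$ on $L^+\cup N_k$. The pullbacks are holomorphic, so $\|\mu_k\|_\infty\le\sup_{N_1}|\nu|$.

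Suppose $\mu_k(z)\ne0$ for infinitely many $k$. The orbit of $z$ enters $N_1$ and is therefore finite. So one of its points has $\nu\ne0$ and lies in every $N_k$, which means that it lies on one of the arcs $\Gamma_j$. The set of such $z$ has measure zero. Hence $\mu_k\to0$ almost everywhere, and $\psi_k=\psi^{\mu_k}\to\id$. For large $k$, take $G_k=\psi_k\circ G\circ\psi_k^{-1}$ and $T_k=\psi_k(T^+)$.
\end{proof}

Applying Lemma \ref{l:rational} and then Lemma \ref{l:hair} gives the following.

\begin{corollary}\label{c:model}
Let $f$, $r$ and $D$ be as in Lemma \ref{l:rational}, and fix $D'$ and $\epsilon>0$. There are a periodic model $(F,L,T)$ of order $q>1/\epsilon$ and a topological embedding $\Phi:\overline{\D}_r\to T$ fixing $0$ such that
\begin{enumerate}
\item $D\subset L$ and $T\not\subset D'$,
\item $|F-f|<\epsilon$ on $D$ and $|\Phi-H_f|<\epsilon$ on $\overline{\D}_r$, and
\item $\Phi$ conjugates a rotation of order $q$ to $F$.
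\end{enumerate}
\end{corollary}

For a continuous map $F$ on a compact set $B$, let
$$\K(F,B)=\{z: F^n(z)\in B\textrm{ for all }n\ge0\}.$$
This set is compact and forward invariant.

\begin{lemma}\label{l:usc}
If an open set $O$ contains $\K(F,B)$, then it contains $\K(G,B)$ for every $G$ sufficiently close to $F$ uniformly on $B$.
\end{lemma}

\begin{proof}
If $G_k\to F$ uniformly and $z_k\in\K(G_k,B)$, then every limit point of $(z_k)$ lies in $\K(F,B)$.
\end{proof}

An \emph{annulus about $0$} is the open region between two disjoint Jordan curves that both surround $0$. By the Schoenflies theorem, every Jordan curve surrounding $0$ has arbitrarily small neighborhoods of this kind.

\begin{theorem}\label{t:step}
Let $(F,L,T)$ be a periodic model with $T\not\subset D'$. Let $C\subset T$ be a Jordan curve surrounding $0$ with $F(C)=C$, let $A\supset C$ be an annulus about $0$, and let $\epsilon>0$. Then there is $g\in\E$ such that
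\begin{enumerate}
\item $|g-F|<\epsilon$ on $L$,
\item $\Delta(g)\not\subset D'$, and
\item $g$ has an invariant curve in $A$.
\end{enumerate}
In addition, either one of the following can be arranged.
\begin{enumerate}
\item[(a)] Some cycle of $g$ is within Hausdorff distance $\epsilon$ of a cycle of $F$ in $C$.
\item[(b)] For a given compact set $B\subset L$ with $\K(F,B)\subset\inte T$, we have $\K(g,B)\subset\Delta(g)$ and $A\not\subset\K(g,B)$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{The neighborhoods.} Let $q$ be the order of the model, and let $N$ be a small invariant simply connected neighborhood of $T$. Each point of $N\setminus T$ is close to $\partial T$, so it has an iterate outside $L$. That iterate is also outside $T$, since $F$ is a bijection of $N$ preserving $T$.

Let $H:\D\to N$ be a Riemann map fixing $0$. Then $R=H^{-1}\circ F\circ H$ is a rotation $w\mapsto e^{2\pi ip/q}w$. For $Z\subset N$ write $\tilde Z=H^{-1}(Z)$. Fix $\rho_1<\rho_2<1$ with $\tilde T\subset\D_{\rho_1}$, and put
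$$S=H(\{\rho_1\le|w|\le\rho_2\}).$$
Since $S$ is compact, there is a Jordan domain $M\supset L\cup T$ such that every $F$-orbit in $S$ contains a point outside $\overline M$. Take $M$ so small that $F$ is holomorphic and has no critical points near $\overline M$. Finally, let $N'$ be an invariant simply connected neighborhood of $T$ whose closure lies in $M\cap H(\D_{\rho_1})$.

\smallskip
\emph{The vector field.} Choose $b\in\tilde N'\setminus\tilde T$ with $H(b)\notin D'$. For instance, $H(b)$ can be taken just beyond a point of $T$ of largest modulus. Let $W$ be the inside of $\tilde C$. The map $w\mapsto w^q$ sends $\overline W$ to a closed Jordan domain. Join its boundary to $b^q$ by an arc that lies in the image of $\tilde N'$ and otherwise avoids this closed domain. The preimage of the closed domain together with the arc is an $R$-invariant full continuum $Y\subset\tilde N'$. It consists of $\overline W$ and $q$ disjoint arcs, and it contains $b$.

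Pick $a'\in\tilde C$, and pick $a\notin Y$ so close to $a'$ that the following hold. The segment $[a,a']$ lies in $\tilde N'$, its image under $H$ lies in $A$, and the $F$-cycle of each point of that image is within $\epsilon/2$ of the $F$-cycle of $H(a')$.

Consider $R$-invariant simply connected neighborhoods $\Omega$ decreasing to $Y$, with Riemann maps $h:\D\to\Omega$ normalized by $h(0)=0$ and $h'(0)>0$. The interior of $Y$ is $W$. By Carath\'eodory's kernel theorem, these maps converge locally uniformly to the Riemann map of $W$. So we can fix $\Omega\subset\tilde N'\setminus\{a\}$ and $s_0<1$ with $H(h(\partial\D_{s_0}))\subset A$. Choose $s_0<s<r<1$ with $Y\subset h(\D_s)$. The curve $h(\partial\D_r)$ separates $a'$ from $a$, so it meets $[a,a']$.

Apply Theorem \ref{t:fields} with $n$ large. Take $X=X_n^*$ in case (a) and $X=X_n$ in case (b), and put $V=h_n(\D_s)$. Then
$$b\in V,\qquad\overline V\subset\Omega,\qquad H(h_n(\partial\D_{s_0}))\subset A.$$
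The nodes become dense in $h(\partial\D_r)$. So in case (a), $X$ has a zero $w_0\in\Omega$ such that the $F$-cycles of $H(w_0)$ and $H(a')$ are at distance less than $\epsilon$.

\smallskip
\emph{The perturbation.} Let $\chi$ be a smooth radial function that equals $1$ near $\overline{\D}_{\rho_1}$ and has compact support in $\D_{\rho_2}$. Let $\xi_t$ be the flow of $\chi X$, which commutes with $R$. For small $t>0$, the map $\xi_t$ agrees on $\D_{\rho_1}$ with the holomorphic flow of $X$. Define
$$F_t=H\circ R\circ\xi_t\circ H^{-1}\ \textrm{ on }N,\qquad F_t=F\ \textrm{ on }M\setminus N.$$
This is $F$ composed with a diffeomorphism that tends to the identity in $C^1$ as $t\to0$, and it is holomorphic off $S$. For small $t$, every $F_t$-orbit starting in $S$ leaves $M$ within $q$ steps.

Let $t$ tend to $0$ through positive values for which $p/q+t$ is Diophantine. Lemma \ref{l:glue} gives maps $\psi_t\to\id$ such that $G_t=\psi_t\circ F_t\circ\psi_t^{-1}$ is holomorphic and has no critical points on the Jordan domain $\psi_t(M)$. Also $G_t\to F$ locally uniformly on $M$. The set $H(V)\subset M$ is $F_t$-invariant, so $\psi_t$ is conformal on it. Therefore
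$$\Phi_t(w)=\psi_t(H(h_n(sw))),\qquad w\in\D,$$
is a conformal conjugacy from the rotation by $p/q+t$ to $G_t$.

For small $t$ we have $|G_t-F|<\epsilon$ on $L$, the point $\psi_t(H(b))\in\Phi_t(\D)$ is outside $D'$, and $\Phi_t(\partial\D_{s_0/s})\subset A$. Fix such a $t$, and let $g\in\E$ be a sufficiently good approximation of $G_t$ from Corollary \ref{c:entire}. Then (i), (ii) and (iii) hold.

\smallskip
\emph{Case (a).} The $R$-orbit of $w_0$ consists of zeros of $X$, so the $F$-cycle of $H(w_0)$ is also a cycle of $F_t$. For small $t$, the map $F_t^q=H\circ\xi_{qt}\circ H^{-1}$ is holomorphic on the connected set $N'$. It is not the identity, since its derivative at $0$ is $e^{2\pi iqt}$. So $\psi_t(H(w_0))$ is an isolated fixed point of $G_t^q$. By Hurwitz's theorem $g^q$ has a fixed point nearby. Its cycle satisfies (a) if $t$ is small and $g$ is close enough to $G_t$.

\smallskip
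\emph{Case (b).} We claim that for small $t$, any point $w$ with $\xi_{jt}(w)\in\tilde T$ for all $j\ge0$ lies in $V$. If not, a limit of counterexamples as $t\to0$ is a point outside $V$ whose forward $X$-trajectory stays in $\tilde T$. The set $V$ is invariant under the flow in both directions. So the trajectory stays in the compact set $\tilde T\setminus V$, where $X$ has no zeros. By the Poincar\'e--Bendixson theorem, $\tilde T\setminus V$ contains a closed trajectory. This must surround a zero of $X$, hence $0$, hence the connected set $V$. Since $T$ is full we get $V\subset\tilde T$, which contradicts $b\in V\setminus\tilde T$.

By Lemma \ref{l:usc}, for small $t$ the set $\K(G_t,B)$ lies in a fixed compact subset of $\inte T$, and hence in $\psi_t(T)$. It is forward invariant and $\tilde T$ is $R$-invariant, so the claim applies to $H^{-1}(\psi_t^{-1}(z))$ for each $z\in\K(G_t,B)$. Thus $\K(G_t,B)\subset\Phi_t(\D)$.

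By Lemma \ref{l:usc} again, for $g$ close to $G_t$ the set $\K(g,B)$ lies in a fixed compact subset of $\Phi_t(\D)$. That subset lies in $\Delta(g)$ by Corollary \ref{c:entire}. Finally $a\notin\overline V$, so for small $t$ the point $H(a)\in A$ is not in $\Phi_t(\D)$.
\end{proof}

\section{Siegel disks}

A continuum is \emph{hereditarily indecomposable} if, whenever two of its subcontinua meet, one contains the other. Such a continuum contains no arc. A continuum is \emph{circle-like} if it maps continuously onto a circle with fibers of arbitrarily small diameter. A \emph{pseudo-circle} is a hereditarily indecomposable, circle-like plane continuum that separates the plane \cite{Bing,Fearnley}.

Let $a:\R\to\R$ be continuous with $a(t+1)=a(t)+1$. We say that $a$ is \emph{$\delta$-crooked} if, whenever $s\le t$ and $|a(s)-a(t)|\le3$, there are $u$ and $v$ with
\begin{equation}\label{e:crooked}
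s\le u\le v\le t,\qquad|a(u)-a(t)|\le\delta,\qquad|a(v)-a(s)|\le\delta.
\end{equation}
The induced map of $\R/\Z$ is also denoted by $a$.

\begin{lemma}\label{l:crooked}
Fix $\delta>0$, $q\in\mathbb N$ and $0<r<r'$. There are a $\delta$-crooked function $a$ and a Jordan curve $c:\R/\Z\to\{r<|w|<r'\}$ such that $\arg c(t)=2\pi a(t)$ and the image of $c$ is invariant under the rotations of order $q$.
\end{lemma}

\begin{proof}
Define paths $\beta_m$ in $[0,m]$, running from $0$ to $m$, as follows. The paths $\beta_1$ and $\beta_2$ are linear. For $m\ge2$, the path $\beta_{m+1}$ has three parts: first $\beta_m$, then $1+\beta_{m-1}$ run backwards, then $1+\beta_m$.

We show by induction that each of these paths satisfies \eqref{e:crooked} with $\delta=1$ for all $s\le t$. This is clear for $\beta_1$ and $\beta_2$, and the property is preserved by reversing a path. For $\beta_{m+1}$ we may assume that the values at $s$ and $t$ differ. After passing to a subinterval with the same end values, we may also assume that all values on $(s,t)$ lie strictly between them. If $[s,t]$ lies in one part, the inductive hypothesis applies. Otherwise $(s,t)$ contains one of the two junctions, where the values are $m$ and $1$. Values above $m$ occur only in the third part, and values below $1$ only in the first. It follows that $(s,t)$ contains both junctions, that $\beta_{m+1}(s)<1$, and that $\beta_{m+1}(t)>m$. The junctions then serve as $u$ and $v$.

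Let $\ell\ge1/\delta$ be a multiple of $q$, and put $m=3\ell+2$. Let $\beta:\R\to\R$ satisfy $\beta(x+1)=\beta(x)+1$ and run through the first two parts of $\beta_{m+1}$ on $[0,1]$. Each part of $\beta$ has range of length at least $m-1>3\ell$. Any two consecutive parts occur in a translate of $\beta_{m+1}$. If $0<|\beta(s)-\beta(t)|\le3\ell$, then a subinterval chosen as above contains no whole part, so it lies in two consecutive parts. Hence $a(t)=\beta(\ell t)/\ell$ is $\delta$-crooked.

The function $t-a(t)$ has period $1/q$. For small $\kappa>0$ put
$$c(t)=\sqrt{rr'}\,\exp\bigl(\kappa(t-a(t))+2\pi i\,a(t)\bigr).$$
Then $r<|c(t)|<r'$ and $c(t+1/q)=e^{2\pi i/q}c(t)$. If $c(t)=c(t')$, then $t-t'=a(t)-a(t')$ is an integer. So $c$ is a Jordan curve.
\end{proof}

\begin{theorem}\label{t:Siegel}
Let $A$ be any annulus about $0$. There is a transcendental entire function $f$ without critical points that has a Siegel disk $\Delta$ centered at $0$ such that
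\begin{enumerate}
\item $\Delta$ is bounded and $\partial\Delta\subset A$,
\item $\partial\Delta$ is a Hausdorff limit of periodic cycles of $f$, and
\item $\partial\Delta$ is a pseudo-circle.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose disks $D_1\subset D_2\subset\cdots$ exhausting $\C$, with $\overline A\subset\inte D_1$. We construct functions $f_n\in\E$ with $\Delta(f_n)\not\subset D_n$, and closed annuli
$$A_n=H_{f_n}(\{r_n\le|w|\le r_n'\}),\qquad A_1\subset A,\qquad A_{n+1}\subset\inte A_n.$$
Let $\pi_n:A_n\to\R/\Z$ send $H_{f_n}(w)$ to $\arg w/2\pi$. Each $A_n$ will be so thin that the fibers of $\pi_n$ have diameter less than $1/n$. By compactness we can then fix $\delta_n\in(0,1/4)$ such that, for $z,z'\in A_n$,
\begin{equation}\label{e:fibers}
\operatorname{dist}(\pi_n(z),\pi_n(z'))\le3\delta_n\quad\Longrightarrow\quad|z-z'|<1/n.
\end{equation}
We also require the following.
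\begin{enumerate}
\item[(1)] $|f_{n+1}-f_n|<\epsilon_n$ on $D_n$. Here $\epsilon_n\le2^{-n}$ may be chosen as small as we like once $f_n$ is known.
\item[(2)] There are a $\delta_n$-crooked function $a_n$ and a continuous map $\rho_n:A_{n+1}\to\R/\Z$ with $\operatorname{dist}(\pi_n,a_n\circ\rho_n)<\delta_n$ on $A_{n+1}$.
\item[(3)] $f_{n+1}$ has a cycle in $\inte A_n$ whose image under $\pi_n$ is $2\delta_n$-dense in $\R/\Z$.
\end{enumerate}

To begin, let $T$ be a closed round disk with $D_1\subset\inte T$. Then $(\id,D_1,T)$ is a periodic model, and every Jordan curve in $A$ is invariant. Theorem \ref{t:step} gives $f_1\in\E$ with $\Delta(f_1)\not\subset D_1$ and with an invariant curve in $A$. Let $A_1$ be a thin annulus of invariant curves around it.

Suppose $f_n$ and $A_n$ are given. Fix a closed round annulus $E$ about $0$ inside $\{r_n<|w|<r_n'\}$. Choose $r>r_n'$ such that $H_{f_n}$ is defined near $\overline{\D}_r$ and $H_{f_n}(\D_r)\not\subset D_n$. Corollary \ref{c:model} gives a periodic model $(F,L,T)$ of order $q>1/\delta_n$, with $D_n\subset L$, $T\not\subset D_{n+1}$ and $|F-f_n|<\epsilon_n/2$ on $D_n$. We may take the embedding $\Phi$ so close to $H_{f_n}$ that
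$$\Phi(E)\subset\inte A_n,\qquad\operatorname{dist}\bigl(\pi_n(\Phi(w)),\arg w/2\pi\bigr)<\delta_n/2\quad(w\in E).$$
Lemma \ref{l:crooked} gives a $\delta_n$-crooked function $a_n$ and a curve $c$ in $E$ with $q$-fold symmetry. The image $C$ of $\Phi\circ c$ is an $F$-invariant Jordan curve in $T$ surrounding $0$. Every $F$-cycle in $C$ has $\delta_n$-dense image under $\pi_n$.

Extend $(\Phi\circ c)^{-1}:C\to\R/\Z$ to a continuous map $\rho_n$ near $C$. The inequality in (2) holds on $C$, hence on some annulus $A'$ about $0$ with $C\subset A'\subset\inte A_n$. Apply Theorem \ref{t:step}(a) to $C$, $A'$ and $D_{n+1}$, with $\epsilon$ small. Call the resulting function $f_{n+1}$, and let $A_{n+1}\subset A'$ be a thin annulus of its invariant curves. Then (1), (2) and (3) hold, which completes the induction.

By (1), $f_n$ converges locally uniformly to an entire function $f$ with $f(0)=0$ and $|f'(0)|=1$. By Hurwitz's theorem $f$ has no critical points. No iterate of $f_{n+1}$ is the identity, so the cycle in (3) persists under small holomorphic perturbations on $D_1$. Choose the later $\epsilon_j$ so small that $f$ has a cycle $Z_n\subset A_n$ whose image under $\pi_n$ is $3\delta_n$-dense. The function $f_2$ is not linear, by (3), so we may arrange in the same way that $f$ is not linear. Having no critical points, $f$ is then transcendental.

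Let $I_n$ and $O_n$ be the bounded and unbounded components of $\C\setminus A_n$. Then $\overline{I_n}\subset I_{n+1}$ and $\overline{O_n}\subset O_{n+1}$. Put
$$\Lambda=\bigcap_nA_n,\qquad I=\bigcup_nI_n,\qquad O=\bigcup_nO_n.$$
The complement of the continuum $\Lambda$ is the disjoint union of the open sets $I$ and $O$. So $\Lambda$ separates the plane and $\partial I\subset\Lambda$. Each fiber of $\pi_n$ is an arc of diameter less than $1/n$ joining $I$ to $O$. It follows that $\Lambda=\partial I$ and that $\pi_n(\Lambda)=\R/\Z$. In particular $\Lambda$ is circle-like. By \eqref{e:fibers}, the Hausdorff distance between $Z_n$ and $\Lambda$ is at most $1/n$.

We have $f_n(I_n)=I_n\subset D_1$. Hence $f^j(z)=\lim_nf_n^j(z)\in D_1$ for all $z\in I$ and $j\ge0$. By Montel's theorem the connected set $I$ lies in the Fatou set. So the indifferent fixed point $0$ is the center of a Siegel disk $\Delta\supset I$. The open set $\Delta$ meets none of the cycles $Z_n$, so it does not meet their limit $\Lambda=\partial I$. Therefore $\Delta=I$, which proves (i) and (ii).

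It remains to show that $\Lambda$ is hereditarily indecomposable. Suppose that subcontinua $P,Q\subset\Lambda$ share a point $z_0$, and that there are points $x\in P\setminus Q$ and $y\in Q\setminus P$. Fix $n$ such that $\operatorname{dist}(x,Q)$ and $\operatorname{dist}(y,P)$ exceed $1/n$, and drop the subscript $n$. By \eqref{e:fibers},
\begin{equation}\label{e:far}
\operatorname{dist}(\pi(y),\pi(P))>3\delta,\qquad\operatorname{dist}(\pi(x),\pi(Q))>3\delta.
\end{equation}
So on each of $P$ and $Q$ the map $\pi$ lifts to a real function whose range has length less than $1$. By (2), $\pi$ is homotopic to $a\circ\rho$, and hence to $\rho$. Thus $\rho$ has real lifts $\rho_P$ on $P$ and $\rho_Q$ on $Q$, which we choose to agree at $z_0$. By (2) again, $a\circ\rho_P$ and $a\circ\rho_Q$ have ranges of length less than $1+2\delta$.

Put $s=\rho_P(x)$ and $t=\rho_Q(y)$. Then $|a(s)-a(t)|\le3$, and by symmetry we may assume $s\le t$. Take $u\le v$ as in \eqref{e:crooked}. If $u=\rho_P(z)$ for some $z\in P$, then $\pi(z)$ is within $3\delta$ of $\pi(y)$, contrary to \eqref{e:far}. So the interval $\rho_P(P)$, which contains $s$, lies in $(-\infty,u)$. In the same way $\rho_Q(Q)\subset(v,\infty)$. This is impossible, because $\rho_P(z_0)=\rho_Q(z_0)$.
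\end{proof}

We write $d_H$ for Hausdorff distance.

\begin{corollary}\label{c:Hausdorff}
Let $J$ be a Jordan curve bounding a domain $U\subset\C$, and let $\delta>0$. Some transcendental entire function has a bounded Siegel disk $\Delta$ whose boundary is a pseudo-circle, with $d_H(J,\partial\Delta)<\delta$ and $d_H(U,\Delta)<\delta$.
\end{corollary}

\begin{proof}
After a translation we may assume $0\in U$. Choose an annulus $A\supset J$ about $0$ that lies within $\delta/3$ of $J$, and such that every point of $J$ is within $\delta/3$ of both components of $\C\setminus A$; see \cite[Lemma 2.1]{Lindsey}. Take $\Delta$ from Theorem \ref{t:Siegel}. Like $U$, it contains the bounded component of $\C\setminus A$ and avoids the unbounded one. So $d_H(U,\Delta)\le2\delta/3$. Also $\partial\Delta\subset A$, and $\partial\Delta$ meets every closed disk of radius $\delta/3$ centered on $J$. So $d_H(J,\partial\Delta)\le\delta/3$.
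\end{proof}

\section{Cremer points}

In Section 3 the roots of $\omega_n$ became cycles that confine the Siegel disk. We now use the fields $X_n$, which have no such roots, to destroy the Siegel disk without creating cycles near the fixed point.

\begin{theorem}\label{t:Cremer}
There is a transcendental entire function $f$ without critical points such that
\begin{enumerate}
\item $0$ is a Cremer fixed point of $f$, and
\item $\{0\}$ is the only periodic cycle of $f$ contained in the closed unit disk.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $D_n=\overline{\D}_n$ and $B=D_1$. We construct $f_n\in\E$ with
$$\Delta(f_n)\not\subset D_n\qquad\textrm{and}\qquad\K(f_n,B)\subset\Delta(f_n).$$
Let $f_1$ be a Diophantine rotation, so that $\Delta(f_1)=\C$.

Suppose $f_n$ is given, and let $0<\epsilon_n\le2^{-n}$. Choose $r'<r$ such that $H_{f_n}$ is defined near $\overline{\D}_r$ and
$$\K(f_n,B)\subset H_{f_n}(\D_{r'})\not\subset D_n.$$
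Apply Corollary \ref{c:model} with $D=D_n$, $D'=D_{n+1}$ and $\epsilon$ small. Then $\K(F,B)\subset H_{f_n}(\D_{r'})$ by Lemma \ref{l:usc}. Since $\Phi$ is close to $H_{f_n}$, the curve $\Phi(\partial\D_r)$ winds once around every point of $H_{f_n}(\D_{r'})$. Hence $\K(F,B)\subset\Phi(\D_r)\subset\inte T$.

Let $C$ be the image under $\Phi$ of a circle about $0$ so small that $C$ lies in an annulus $A\subset\D_{1/n}$ about $0$. Theorem \ref{t:step}(b) gives $f_{n+1}$ with both required properties and with $|f_{n+1}-f_n|<\epsilon_n$ on $D_n$. It also gives a point $z_n\in\D_{1/n}$ whose $f_{n+1}$-orbit leaves $B$.

We claim that every entire function $g$ that fixes $0$ and is close enough to $f_{n+1}$ on $B$ has the following properties.
\begin{enumerate}
\item[(1)] The $g$-orbit of $z_n$ leaves $B$.
\item[(2)] $g'(0)^j\ne1$ for $1\le j\le n$.
\item[(3)] $B$ contains no cycle of $g$ of period at most $n$, other than $\{0\}$.
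\end{enumerate}
The first two are clear. If (3) failed for a sequence $g_k\to f_{n+1}$, then along a subsequence the offending cycles would have a common period $j$ and converge to a cycle of $f_{n+1}$ in $B$. That cycle lies in $\K(f_{n+1},B)\subset\Delta(f_{n+1})$, so it is $\{0\}$. But $0$ is a simple zero of $f_{n+1}^j(z)-z$. By Hurwitz's theorem $g_k^j(z)-z$ has only one zero near $0$, and this zero is $0$ itself. This proves the claim.

Choose the numbers $\epsilon_j$ to decrease so fast that the entire function $f=\lim f_j$ satisfies (1), (2) and (3) for every $n$. Then $|f'(0)|=1$, and $f'(0)$ is not a root of unity by (2). By (1), no neighborhood of $0$ inside $B$ is invariant, so $0$ is a Cremer point. Statement (ii) follows from (3). By Hurwitz's theorem $f$ has no critical points. It is not linear, so it is transcendental.
\end{proof}

\section{Discussion}

Siegel disks are known to be Jordan domains for rational maps when the rotation number has bounded type \cite{Zhang}. The same holds for quadratic polynomials for almost every rotation number \cite{PZ} and for rotation numbers of high type \cite{Cheraghi,SY}. Zakeri \cite{Zakeri} treated entire functions of the form $Pe^Q$, with $P$ and $Q$ polynomials, in the bounded type case. In the other direction, the closest earlier result is the following.

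\begin{theorem}\cite{Cheritat}
There is an injective holomorphic map, defined on a domain in $\C$, with a Siegel disk that is compactly contained in that domain and whose boundary is a pseudo-circle.
\end{theorem}

For Cremer points the history is similar. Yoccoz \cite{Yoccoz} proved that those of quadratic polynomials have small cycles, and P\'erez-Marco \cite{PM} constructed nonlinearizable germs without small cycles.

Theorems \ref{t:Siegel} and \ref{t:Cremer} do not follow by approximating these local examples with entire functions, since neither property is preserved by small perturbations. Our construction enlarges the domain and refines the dynamics in alternation. It relies on a periodic continuum that leaves the disk on which the map has already been fixed, and it enlarges that disk infinitely often. For this reason it gives no information about polynomials or rational maps.

\bigskip
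\noindent\textbf{Question.} Can the functions in Theorems \ref{t:Siegel} and \ref{t:Cremer} be chosen to have finitely many singular values, or finite order of growth?

\bigskip
\noindent\textbf{Question.} Which rotation numbers occur for bounded Siegel disks of entire functions that are not Jordan domains?

\end{document}
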